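# A sharp genus bound for the Gromov–Witten invariants of curves through points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the BPS number of genus $g$, degree $d$ curves through $2d$ points of $\mathbb P^3$ vanishes for $g>d^{3/2}-2d+1$, and equals $1$ when $g=d^{3/2}-2d+1$. These numbers are also Gopakumar–Vafa invariants of a blowup of $\mathbb P^3$ at points. The vanishing is a property of the virtual class, since smooth curves of much larger genus do pass through $2d$ general points. We extend the bound to all primary invariants of $\mathbb P^3$, and we find the sharp constant for point counts on every Fano threefold of Picard rank one. The proofs use wall-crossing for stable pairs.

## 1 Introduction

Let $X$ be a smooth projective threefold. In a Calabi–Yau or Fano curve class, the Gromov–Witten invariants of $X$ in all genera are governed by finitely many integers, the BPS numbers (see [P, DW, DIW]). The largest genus with a nonzero BPS number tells us how many invariants must be computed before all the others are known.

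For a super-rigid $\mathbb P^1$ only genus zero survives, by Faber and Pandharipande [FP]. Bryan and Karp [BK] and Karp, Liu and Mariño [KLM] found the same for certain classes on trees of rational curves. They identified the local invariants with invariants $\langle d;a_1,\dots,a_M\rangle_g$ of a blowup of $\mathbb P^3$ at points, and simplified these by Cremona transformations. For general classes, Doan and Walpuski asked for an analogue of Castelnuovo's bound, in both the Calabi–Yau and the Fano case [DW, Section 1.3]. Bounds for Calabi–Yau threefolds were proved by Liu and Ruan [LR], Liu [Liu], and Li, Liu, Perry and Zhao [LLPZ]. Zhang [Zh] treated primitive Calabi–Yau classes of symplectic manifolds. These bounds are quadratic in the degree, and they are proved by showing that curves of larger genus do not exist.

In this paper, we will show that counts of curves through points obey a bound of order $d^{3/2}$, although the moduli spaces are nonempty far beyond it.

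### 1.1 Curves through points

Let $X$ be a complex Fano threefold with
$$\operatorname{Pic}X=\mathbb ZH,\qquad -K_X=\iota H,\qquad H^3=D.$$
Let $L\in H^4(X)$ satisfy $H\cdot L=1$. For $2a+b=\iota d>0$, Pandharipande [P] defines the BPS numbers $n^g_d(a,b)$ by
$$\sum_g\langle \mathrm{pt}^aL^b\rangle_{g,d}\,\lambda^{2g-2}=\sum_g n^g_d(a,b)\,\lambda^{2g-2}\left(\frac{\sin(\lambda/2)}{\lambda/2}\right)^{2g-2+\iota d}.$$
We write $n^g_d$ when $b=0$.

**Fact 1** (Zinger [Zi], Doan–Walpuski [DW]). *For a generic compatible almost complex structure, $n^g_d(a,b)$ is the signed count of embedded pseudoholomorphic curves of genus $g$ satisfying the incidence conditions. It vanishes for $g\gg0$.*

**Theorem 1** (Space curves through $2d$ points). *Let $X=\mathbb P^3$. Then*
$$n^g_d=\begin{cases}0&\text{if } g>d^{3/2}-2d+1,\\ 1&\text{if } g=d^{3/2}-2d+1.\end{cases}$$

Equality occurs when $d=m^2$ and $g$ is the genus of a complete intersection of two surfaces of degree $m$. By Fact 1, an embedded curve of this degree and genus passes through $2m^2$ generic points for a generic almost complex structure.

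The blowup formula of He, Hu, Ke and Qi [HHKQ, Theorem 1.1] gives, in the notation of [KLM],
$$\sum_g\langle d;1^{2d}\rangle_g\,\lambda^{2g-2}=\sum_g n^g_d\,\bigl(2\sin(\lambda/2)\bigr)^{2g-2}.$$
The cases $d=1,3$ are the super-rigid $\mathbb P^1$ and the closed topological vertex. Theorem 1 bounds the length of this sum for every $d$.

It is useful to compare with actual curves. If $s<t$ and $2st<\binom{s+3}{3}$, then a smooth complete intersection of type $(s,t)$ passes through $2d=2st$ general points. Indeed, $2d$ general points impose independent conditions on the sections of the normal bundle, both for a smooth surface $S$ of degree $s$ and for a smooth curve in $|\mathcal O_S(t)|$. These curves reach genus of order $d^{5/3}$. Type $(7,8)$ already has $d=56$ and $g=309$, while $n^{309}_{56}=0$.

### 1.2 Other insertions and other threefolds

**Theorem 2** (Points and lines). *Let $X=\mathbb P^3$. Then $n^g_d(a,b)=0$ whenever*
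$$g-1+2d>d^{3/2}+\frac{b(b+6)}{32}.$$

The coefficient $1/32$ is optimal. The curves of maximal genus are plane curves, and three points fix the plane. On the linear system in this plane the obstruction bundle is a sum of copies of $\mathcal O(-1)$. So $n^g_d(3,4d-6)=\pm1$ for $g=\binom{d-1}2$ and $d\ge2$.

**Theorem 3** (Fano threefolds). *Let $X$ be any Fano threefold of Picard rank one. Then $n^g_d=0$ whenever*
$$g-1+\frac{\iota d}2>\frac{d^{3/2}}{\sqrt D}+\frac{4d}{3\iota D}.$$
*Moreover,*
$$\limsup_{d\to\infty}\ d^{-3/2}\max\{g:n^g_d\neq0\}=\frac1{\sqrt D}.$$

The exponent $3/2$ is that of the bound on the spin of a five-dimensional black hole (see Katz–Klemm–Vafa [KKV]). On the quintic threefold, by contrast, BPS numbers survive up to quadratic genus [LR]. We do not determine the exact maximal genus when $d$ is not a square, and we do not treat points of higher multiplicity.

### 1.3 Virtual surfaces

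Surfaces of degree $s$ in $\mathbb P^3$ form a linear system of dimension about $s^3/6$. However, moduli spaces of sheaves on these surfaces have virtual dimension $2s^2+1$. So a surface of degree $s$ can *virtually* pass through only $2s^2+1$ points. A curve violating the bound of Theorem 1 has a part of degree greater than $s^2$ on a surface of degree $s$, for some $s$. That part would have to account for at least $2s^2+2$ of the points.

We make this precise by wall-crossing. Tilt stability was applied to the genus of space curves by Macrì and Schmidt [MS], and the rank estimate for large walls goes back to Coskun and Huizenga [CH]. Our path of stability conditions follows Schmidt [S2]. The master spaces are those of Thaddeus [Th], with flags as in Mochizuki [Mo] and Joyce [J]. Reduction to rank zero invariants is due to Feyzbakhsh and Thomas [FT] for Calabi–Yau threefolds, and to Karpov [Ka] for Fano threefolds with even canonical class. What we add is the dimension count above, together with a framing functor for the complexes that occur (Lemma 9).

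## 2 Stable pairs

Here we deduce Theorems 1–3 from two propositions on stable pairs. The propositions are proved in Section 5.

Let $P_n(X,d)$ be the moduli space of stable pairs [PT], with universal complex $\mathbb I$. Fix $p\in X$. The point insertion is $\kappa=c_2(\mathbb I|_p)$, and the line insertion is $\tau=\pi_*(c_2(\mathbb I)\cdot L)$. Define
$$Z_{a,b}(q)=\sum_nq^n\int_{[P_n(X,d)]^{\rm vir}}\kappa^a\tau^b .$$
We put $e=\iota d/2-n$. This is $\mathrm{ch}_3$ of the complex.

**Fact 2** (The GW/pairs correspondence; [MOOP, PP] for $\mathbb P^3$, Pardon [Pa] in general).
$$\log\Bigl(1+\sum_{a,b}Z_{a,b}\frac{t_1^at_2^b}{a!\,b!}\Bigr)=\sum_{a,b}\frac{t_1^at_2^b}{a!\,b!}\sum_gn^g_d(a,b)\,q^{1-g}(1+q)^{2g-2+\iota d}.$$

**Proposition 4.** *The coefficient of $q^{\iota d/2-e}$ in $Z_{a,b}$ vanishes in the following cases:*

*(i) $X=\mathbb P^3$ and $e>d^{3/2}+b(b+6)/32$.*

*(ii) $b=0$ and $e>d^{3/2}/\sqrt D+4d/(3\iota D)$.*

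**Proposition 5.** *If $d=Dm^2$ with $m$ a positive integer, then $Z_{\iota d/2,\,0}=q^{\iota d/2-Dm^3}(1+O(q))$.*

*Proof of Theorems 1–3.* Say that a family of series indexed by $(a,b)$ is *bounded by $B(d,b)$* if each has order at least $\iota d/2-B(d,b)$ at $q=0$. If $B$ is superadditive, this property is preserved by $\log$ and $\exp$. By Fact 1, the inner sum in Fact 2 has lowest term $n^g_d(a,b)q^{1-g}$, where $g$ is maximal with nonzero BPS number. Both bounds in Proposition 4 are superadditive, so all the vanishing statements follow.

Let $X=\mathbb P^3$, $b=0$ and $d=m^2$. Since $d^{3/2}$ is strictly superadditive, products of two or more series do not contribute to the coefficient of $q^{2d-m^3}$ in the logarithm. This coefficient is therefore $1$, by Proposition 5.

Finally, suppose the limit superior in Theorem 3 were smaller than $1/\sqrt D$. For $b=0$, the logarithm would then be bounded by $Ad^{3/2}+A'd$ for some $0\le A<1/\sqrt D$ and some $A'$. The same would hold for the $Z_{a,0}$, contradicting Proposition 5 for large $m$. ∎

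## 3 Construction

### 3.1 Tilt stability

Write $\mathrm{ch}(E)=r+xH+yH^2+zH^3$, and identify the class of $E$ with $(r,x,y,z)$. Let $x^\beta,y^\beta,z^\beta$ be the corresponding coefficients of $e^{-\beta H}\mathrm{ch}(E)$, and let $\Delta=x^2-2ry$. By Riemann–Roch,
$$\mathrm{vd}(E):=1-\chi(E,E)=1-r^2+\tfrac12\iota D\,\Delta. \tag{1}$$
In particular $\iota D$ is even.

The heart $\mathrm{Coh}^\beta$ consists of two-term complexes whose $\mathcal H^{-1}$ has all slopes $x/r\le\beta$ and whose $\mathcal H^0$ has all slopes $>\beta$. Torsion sheaves have slope $+\infty$. For $\alpha>0$, tilt stability on $\mathrm{Coh}^\beta$ is defined by
$$\nu_{\alpha,\beta}=\frac{y^\beta-\alpha^2r/2}{x^\beta}.$$

**Fact 3** ([BMT, BMS]; part (c) is [Ma, S1, Li]; see also [BMSZ, Section 2]).

*(a) Tilt stability is open in $(\alpha,\beta)$, with locally finite walls. Semistable objects satisfy $\Delta\ge0$. If $\Delta=0$ and $r\ne0$, they remain semistable throughout their side of the line $\beta=x/r$. Line bundles, shifted to lie in $\mathrm{Coh}^\beta$, are semistable.*

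*(b) Let $W$ be a semicircle centered on the axis $\alpha=0$, at whose top point $y^\beta(F)=\alpha^2r(F)/2$. If $F$ is semistable of finite slope at one point of $W$, it is so at every point of $W$.*

*(c) If $F$ is semistable with $\nu_{\alpha,\beta}(F)=0$, then $z^\beta\le\alpha^2x^\beta/6$.*

A semistable object with $r=0$ and $x>0$ satisfies the following inequality (see [MS]):
$$z\le \frac{y^2}{2x}+\frac{x^3}{24}. \tag{2}$$
Indeed, by (b) it is semistable at some point of the line $\beta=y/x$, where $\nu=0$. A wall meeting this line at height $\alpha$ produces factors of positive and of negative rank. Each has $x^\beta\geq\alpha$, because $\Delta\ge0$. So the object is semistable at some $\alpha\le x/2$, and (c) gives (2).

From now on we consider a class
$$v=(1,0,-\delta,z),\qquad \delta=d/D\ge0,\qquad z=e/D.$$
For $c>\sqrt{2\delta}$, put $\rho=\sqrt{c^2-2\delta}$ and $s_\pm=c\pm\rho$. Let $W_c$ be the semicircle with endpoints $\beta=-s_\pm$. Along $W_c$ we have
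$$\nu_{\alpha,\beta}=\frac{\ell_c}{x^\beta}-(\beta+c),\qquad \ell_c:=y+cx+\delta r .$$
Call $F$ *$c$-semistable* if $\ell_c(F)=0$ and $F$ is semistable of finite slope along $W_c$. Its subobjects then have $\ell_c\le0$, and its quotients have $\ell_c\ge0$. Note that $s_+s_-=2\delta$, and that $c>\frac32\sqrt\delta$ is equivalent to $s_+>2s_-$.

**Lemma 6.** *Let $c>\frac32\sqrt\delta$, and let $F$ be $c$-semistable with $(r,x,y)=(1,0,-\delta)$. Then $F$ is a sheaf. Its torsion subsheaf $T$ is zero or pure of dimension two, and $x(T)\le s_-$. Moreover $\operatorname{Hom}(F,F\otimes K_X)=0$.*

*Proof.* The object $F$ lies in $\mathrm{Coh}^\beta$ for all $\beta\in(-s_+,-s_-)$. If the torsion-free sheaf $\mathcal H^{-1}(F)$ has rank $r_0$, then
$$0=x(F)\ge r_0s_+-(r_0+1)s_-.$$
Since $s_+>2s_-$, this forces $r_0=0$. A subsheaf of dimension at most one would have $\nu=+\infty$, so $T$ is pure. Also $-x(T)=x(F/T)\ge-s_-$.

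Suppose that a map $F\to F\otimes K_X$ has image $A\neq0$ and kernel $K$. By slopes, there is no nonzero map $F/T\to(F/T)\otimes K_X$. So $A(\iota H)\subset T$, and $0<x(A)\le s_-$. The torsion-free quotient of $K$ has rank one and slope
$$-x(A)-x(K\cap T)\ge-2s_->-s_+ .$$
Choose a point of $W_c$ with $\beta<-2s_-$. In $\mathrm{Coh}^\beta$, the sheaf $A$ is a quotient of $F$ and $A(\iota H)$ is a subobject. Hence
$$0\le\ell_c(A)<\ell_c(A)+\iota x(A)=\ell_c(A(\iota H))\le0,$$
a contradiction. ∎

### 3.2 Bridgeland stability

Tilt $\mathrm{Coh}^\beta$ at $\nu_{\alpha,\beta}=0$, and equip the resulting heart with the central charge
$$Z_{\alpha,\beta}=-z^\beta+\alpha^2x^\beta+i\,(y^\beta-\alpha^2r/2).$$

**Fact 4** ([BMS, Section 8], [PiT], [AHLH], [BLMNPS]). *This defines a continuous family of Bridgeland stability conditions $\sigma_{\alpha,\beta}$ with the support property. For any $\sigma$ in their connected component, the $\sigma$-semistable objects of fixed class and phase form an open substack of the stack of complexes. It is of finite type and has a proper good moduli space.*

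Let $\sigma_c=\sigma_{\rho,-c}$, with central charge $Z_c$. Let $\mathcal P_c$ be its category of semistable objects of phase $0$, an abelian category of finite length. By the definition of the heart, its objects are the complexes $E$ in a triangle
$$F\to E\to Q[-1], \tag{3}$$
where $F$ is $c$-semistable or zero, and $Q$ is a zero-dimensional sheaf. The objects $\mathcal O_p[-1]$ are simple in $\mathcal P_c$.

Put $h_c=\rho^2x^{-c}/6-z^{-c}$. By Fact 3(c), $h_c\ge0$ on $\mathcal P_c$. We compute
$$h_c(v)=\tfrac23c\delta-z,\qquad Z_c(v)=h_c(v)+\tfrac56c\rho^2 . \tag{4}$$
So $C=\{c>\frac32\sqrt\delta: Z_c(v)>0\}$ is an open interval, unbounded above.

The following local description is standard.

**Lemma 7.** *Let $\mathcal P$ be the category of $\sigma_0$-semistable objects of phase $\phi$, where $Z_{\sigma_0}(v)\in\mathbb R_{>0}e^{i\pi\phi}$. For $\sigma$ near $\sigma_0$, put $\theta_\sigma=\operatorname{Im}(Z_\sigma/Z_\sigma(v))$. An object of class $v$ is $\sigma$-semistable of phase near $\phi$ if and only if it lies in $\mathcal P$ and $\theta_\sigma\le0$ on all its subobjects in $\mathcal P$.*

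*Proof.* Let $\sigma$ be within $\epsilon$ of $\sigma_0$. Take either a $\sigma$-semistable object of class $v$, or a $\sigma$-Harder–Narasimhan factor of an object of $\mathcal P$ of class $v$. Its $\sigma_0$-Harder–Narasimhan factors have phases within $2\epsilon$ of $\phi$, and masses at most $2|Z_{\sigma_0}(v)|$. By the support property, finitely many classes are possible. So for small $\epsilon$ all these factors lie in $\mathcal P$, and the claim follows. ∎

For $c\in C$, take a small ball around $\sigma_c$ in the slice $Z(\mathcal O_p)=-1/D$. Let $U_c$ be the half of it where $\operatorname{Im}Z(v)<0$. We shrink these balls freely. Since $U_c$ contains $\sigma_{\rho+\epsilon,-c}$ for small $\epsilon>0$, it meets $U_{\tilde c}$ for all $\tilde c$ near $c$. Hence $U=\bigcup_{c\in C}U_c$ is connected.

A *splitting at $c\in C$* is a decomposition $v=w_1+w_2$ into classes of objects of $\mathcal P_c$ whose parts $F_1,F_2$ in (3) are nonzero. There are finitely many splittings at each $c$. By Lemma 6 applied to $F_1\oplus F_2$, we may order the terms so that
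$$w_2=(0,s,-cs,z_2),\qquad s\in\mathbb Z,\quad 1\le s\le s_-<\sqrt\delta .$$
Write $v'=e^{sH}w_1=(1,0,-d'/D,e'/D)$. Then $d'=\frac D2(s_--s)(s_+-s)$ is a nonnegative integer, and
$$u:=d-d'-Ds^2=Ds\left(c-\tfrac32s\right) \tag{5}$$
is a positive integer. By (1),
$$\mathrm{vd}(w_1)=\iota d',\qquad \mathrm{vd}(w_2)=1+\tfrac12\iota Ds^2. \tag{6}$$
Tensoring with $\mathcal O(sH)$ carries $W_c$ and $\sigma_c$ to the corresponding data for $v'$ with parameter $c-s$. This parameter lies in the interval $C$ of $v'$, since $s_+-s>2(s_--s)$ and $Z_c(w_1)>0$.

**Lemma 8.** *Let $\sigma\in U_c$, and let $E$ be $\sigma$-semistable of class $v$ and phase near $0$.*

*(a) $\operatorname{Ext}^i(E,E)=0$ unless $0\le i\le2$.*

*(b) The classes in a nontrivial decomposition $E=E_1\oplus E_2$ form a splitting at $c$.*

*(c) For $d>0$ and $c\gg0$, these objects $E$ are exactly the stable pairs of class $v$.*

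*Proof.* By Lemma 7, $E\in\mathcal P_c$. Since $\theta_\sigma(\mathcal O_p[-1])>0$, we have
$$\operatorname{Hom}(\mathcal O_p[-1],E)=0\quad\text{for all }p\in X. \tag{7}$$
This gives (b).

For (a), we use Serre duality and (3), in which $F$ is a sheaf by Lemma 6. By (7), $\operatorname{Hom}(E,E\otimes K_X)$ embeds in $\operatorname{Hom}(F,F\otimes K_X)=0$. Also $\operatorname{Hom}(E,E\otimes K_X[-1])=\operatorname{Hom}(Q,F\otimes K_X)=0$. Lower shifts vanish for degree reasons. Negative self-extensions vanish because $E$ lies in a heart.

For (c), take $c$ so large that $s_-<1<s_+$. Then $F$ is torsion-free, hence an ideal sheaf. Its inclusion extends to a map $E\to\mathcal O_X$. The cone of this map is a one-dimensional sheaf, which is pure by (7). So $E$ is a stable pair.

Conversely, let $E$ be a stable pair. It satisfies (7). The function $x+r$ takes nonnegative integer values on $\mathrm{Coh}^{-1}$, and equals $1$ on the ideal sheaf $\mathcal H^0(E)$. A subobject with $x+r=0$ would be a sheaf of dimension at most one, which is impossible. So $\mathcal H^0(E)$ is semistable at the point of $W_c$ with $\beta=-1$, and $E\in\mathcal P_c$. Now $x+r\ge1$ on all $c$-semistable objects. By (7), every proper quotient of $E$ in $\mathcal P_c$ therefore has the form $Q'[-1]$. Lemma 7 shows that $E$ is $\sigma$-semistable. ∎

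For generic $\sigma\in U$, semistable objects of the primitive class $v$ are stable. They form a proper algebraic space $M_\sigma$, which has a virtual class of dimension $\iota d$ by Lemma 8(a). For $c\gg0$ this is the space of stable pairs with its usual virtual class [PT], because $H^{>0}(\mathcal O_X)=0$.

### 3.3 Flags

Fix any $\sigma\in U_c$. Let $\mathcal A$ be the category of $\sigma$-semistable objects with the phase of $v$, and let $\mathfrak M$ be the stack of objects of $\mathcal A$ of class $v$. Subobjects will be taken in $\mathcal A$. A subobject $E'$ of $E\in\mathfrak M$ is a summand of $E'\oplus E/E'\in\mathfrak M$. Only finitely many classes of subobjects occur.

**Lemma 9.** *There is a vector bundle $G$ on $X$ such that, for every nonzero subobject $E'$ of an object of $\mathfrak M$, the group $H^i(E'\otimes G)$ is nonzero exactly when $i=1$.*

*Proof.* The sheaves $F=\mathcal H^0(E)$, for $E\in\mathfrak M$, form a bounded family. Choose $j$ so that $F(j'H)$ has no higher cohomology for all $j'\ge j$. Let $kH$ be a large multiple of a very ample divisor, and choose general $f_1,\dots,f_4\in H^0(\mathcal O(kH))$. They have no common zero, so
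$$G=\ker\bigl(\mathcal O(jH)^{4}\to\mathcal O((j+k)H)\bigr)$$
is a vector bundle.

The pairs consisting of $F$ and a nonzero $(t_1,\dots,t_4)\in H^0(F(jH))^4$ form a family whose dimension does not depend on $k$. Each nonzero $t_i$ has support of positive dimension, by Lemma 6. So the linear condition $\sum f_it_i=0$ on $(f_i)$ has codimension tending to infinity with $k$, uniformly in the pair. For large $k$ and general $(f_i)$ it follows that $H^0(F\otimes G)=0$ for every $F$.

Thus $F\otimes G$ has cohomology only in degree one. By (3), the same holds for $E\otimes G$ and its summands. Finally,
$$h^1(E'\otimes G)=\chi(E'((j+k)H))-4\chi(E'(jH)).$$
This is positive for large $k$, since $\mathcal H^0(E')\ne0$ by (7). ∎

We call such a $G$ a *framing*, and put $V(E)=H^1(E\otimes G)$. This functor is exact and faithful on the objects in question. It defines a vector bundle on $\mathfrak M$, of rank $N$ say. Automorphism groups act faithfully on it, so its frame bundle $R$ is an algebraic space. We have $\mathfrak M=[R/GL_N]$, and $R$ is affine over the good moduli space of $\mathfrak M$.

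A *flagged object* is an object $E\in\mathfrak M$ with a complete flag $V_1\subset\dots\subset V_N=V(E)$. We remove scalar automorphisms by also choosing a generator of $V_1$. A *weight* $\omega$ consists of a rational linear form $\theta$ on classes and rational numbers $\mu_1>\dots>\mu_N$, with $\theta(v)+\sum\mu_i=0$.

A subobject $E'$ has a *type* $(w,J)$. Here $w$ is its class, and $J$ is the set of $i$ at which $\dim(V(E')\cap V_i)$ jumps. Put
$$\deg_\omega(E')=\deg_\omega(w,J)=\theta(w)+\sum_{i\in J}\mu_i .$$
A flagged object is *$\omega$-semistable* if all its subobjects have degree $\le0$. It is *$\omega$-stable* if its proper nonzero subobjects have degree $<0$. We call $\omega$ *regular* if the two notions agree.

This is a GIT problem relative to the good moduli space. Since the Euler form is nondegenerate, $\theta$ is represented by a determinant of cohomology. Combining it with powers of the lines $V_i/V_{i-1}$ gives a relatively ample $\mathbb Q$-line bundle $L_\omega$. One-parameter subgroups with a limit in $R$ correspond to filtrations $E^{\ge j}$ in $\mathcal A$ [AHLH]. Their Hilbert–Mumford weight is $-\sum_j\deg_\omega(E^{\ge j})$. By the relative numerical criterion [GHH], a regular weight therefore gives a proper moduli space $M^\omega$.

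The space $M^\omega$ is smooth over $\mathfrak M$. By Lemma 8(a), it inherits a quasi-smooth derived structure from the derived stack of complexes. Its virtual dimension is $\mathrm{vd}(v)+\binom N2$. The same construction applies to the class of any nonzero subobject.

Let $\mathbb E$ be the universal complex, and let $\Theta$ be the tangent bundle along the flags. A cohomology class is *tautological* if it is a polynomial in the Künneth components of $\mathrm{ch}(\mathbb E)$ and the classes $c_1(V_i/V_{i-1})$. Put $\kappa=c_2(\mathbb E|_p)$. Since $v$ has rank one, $\kappa$ is unchanged by twisting $\mathbb E$ with a line bundle. Define
$$\langle\gamma\rangle_\omega=\int_{[M^\omega]^{\rm vir}}\gamma\cdot c_{\rm top}(\Theta).$$

We say that $v$ is **$a$-null** if, for sufficiently small $U_c$, we have $\langle\kappa^a\gamma\rangle_\omega=0$ for all $\sigma\in U$, all framings, all regular $\omega$ and all tautological $\gamma$. This holds for dimension reasons when $2a>\mathrm{vd}(v)$.

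## 4 Wall-crossing

Fix $v$ and $a\ge0$. Call $c\in C$ *harmless* if, for every splitting at $c$, the class $v'$ is $a'$-null, where
$$a'=\max\{a-\mathrm{vd}(w_2),\,0\}.$$

**Proposition 10.** *Let $c$ be harmless and $U_c$ sufficiently small. Fix $\sigma\in U_c$, a framing, and a tautological class $\gamma$. Then $\langle\kappa^a\gamma\rangle_\omega$ does not depend on the regular weight $\omega$.*

*Proof.* Shrink $U_c$ so that, after twisting, the nullity of each of the finitely many classes $v'$ applies at $\sigma$. Let $\omega_0,\omega_1$ be regular, and put $\omega_t=(1-t)\omega_0+t\omega_1$.

*Generic weights.* There are finitely many types $(w,J)$ with $J$ nonempty and proper. So small perturbations of $\omega_0,\omega_1$ do not change the moduli spaces. On the hyperplane $\sum\mu_i=0$, the linear forms $\sum_J\mu_i$ and $\sum_{J'}\mu_i$ are proportional only if $J'$ is $J$ or its complement. After perturbing, we may thus assume two things. First, no type has degree zero at $t=0$ or $t=1$. Second, two types have degree zero at the same $t$ only if their sets $J$ are equal or complementary. This implies:

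$(*)$ A filtration by subobjects of $\omega_t$-degree zero has at most two nonzero graded pieces.

*The master space.* Over the stack of flagged objects, form the $\mathbb P^1$-bundle $\mathbb P(L_{\omega_0}\oplus L_{\omega_1})$, after clearing denominators. Let $\mathbb M$ be its semistable locus for $\mathcal O(1)$. The two sections meet $\mathbb M$ in $M^{\omega_0}$ and $M^{\omega_1}$. A point off the sections lies in $\mathbb M$ exactly when its flagged object is $\omega_{t_0}$-semistable for some $t_0\in[0,1]$ (see [Th]).

At such a point, a filtration has Hilbert–Mumford weight $-\min_{t\in[0,1]}\psi(t)$, where
$$\psi(t)=\sum_j\deg_{\omega_t}(E^{\ge j}).$$
Suppose this weight is zero for a nontrivial filtration. Then every $E^{\ge j}$ has $\omega_{t_0}$-degree zero. Hence $0<t_0<1$, and the nonnegative affine function $\psi$ vanishes identically. By $(*)$, $\psi$ is a positive multiple of the degree of a single type, which is nonzero at $t=0$. This is a contradiction.

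So all points of $\mathbb M$ are stable, and $\mathbb M$ is a proper quasi-smooth Deligne–Mumford stack.

*Fixed loci.* Let $\mathbb C^\times$ scale the fibers of the $\mathbb P^1$-bundle, with equivariant parameter $\hbar$. The loci $M^{\omega_0}$ and $M^{\omega_1}$ are fixed.

At any other fixed point, the flagged object is nontrivially graded. If it is $\omega_t$-semistable, all its graded pieces have $\omega_t$-degree zero. By $(*)$ there are two of them, of types $(w_1,J_1)$ and $(w_2,J_2)$. By Lemma 8(b), $v=w_1+w_2$ is a splitting.

Let $M_i$ be the moduli space of flagged objects of class $w_i$, for the restriction of $\omega_t$ to the indices in $J_i$. These weights are regular by $(*)$. A direct sum of semistable objects of degree zero is semistable. Moreover, scaling the second summand acts on $L_{\omega_1}\otimes L_{\omega_0}^{-1}$ with nonzero weight. Hence the fixed locus $Y$ with these types is a gerbe over $M_1\times M_2$ with finite structure group.

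Up to twisting by a line bundle,
$$\mathbb E|_Y=\mathbb E_1\oplus(\mathbb E_2\otimes\xi).$$
The fiber coordinate trivializes $L_{\omega_1}\otimes L_{\omega_0}^{-1}$ on $Y$. So the equivariant class $c_1(\xi)$ is a nonzero multiple of $\hbar$, plus tautological classes of $M_1$ and $M_2$.

The fixed parts of $R\mathrm{Hom}(\mathbb E,\mathbb E)$ and of $\Theta$ are their diagonal blocks. Therefore $[Y]^{\rm vir}$ is the pullback of $[M_1]^{\rm vir}\times[M_2]^{\rm vir}$. The moving parts are the off-diagonal blocks. By Grothendieck–Riemann–Roch, their Chern classes are polynomials in $\hbar$ and tautological classes of the $M_i$.

*Localization.* We may assume that $\Phi=\kappa^a\gamma\,c_{\rm top}(\Theta)$ has degree equal to the virtual dimension of $M^{\omega_0}$. Its equivariant integral over $\mathbb M$ is then zero. Virtual localization [GP, AKLPR] gives
$$\pm\frac{\langle\kappa^a\gamma\rangle_{\omega_0}-\langle\kappa^a\gamma\rangle_{\omega_1}}{\hbar}=\sum_Y\int_{[Y]^{\rm vir}}\frac{\Phi}{e(N^{\rm vir})}. \tag{8}$$

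Since $\mathbb E_2$ has rank zero, the restriction of $\kappa$ to $Y$ is $\kappa_1+\eta$. Here $\kappa_1=c_2(\mathbb E_1|_p)$, and
$$\eta=c_2(\mathbb E_2|_p)+c_1(\mathbb E_2|_p)\bigl(c_1(\mathbb E_1|_p)-c_1(\xi)\bigr).$$
Every term of $\eta$ contains a Chern class of positive degree from $M_2$. Also $c_{\rm top}(\Theta)|_Y$ is divisible by $c_{\rm top}(\Theta_1)\,c_{\rm top}(\Theta_2)$, and $c_{\rm top}(\Theta_2)\cap[M_2]^{\rm vir}$ has dimension $\mathrm{vd}(w_2)$.

So in the expansion of $(\kappa_1+\eta)^a$, the terms with more than $\mathrm{vd}(w_2)$ factors $\eta$ contribute zero. The remaining terms are divisible by $\kappa_1^{a'}$, and they contribute zero because $v'$ is $a'$-null. Thus the right side of (8) vanishes. ∎

**Corollary 11.** *Suppose that $d>0$ and every $c\in C$ is harmless. Let $\gamma$ be a polynomial in the Künneth components of $\mathrm{ch}(\mathbb E\otimes\det\mathbb E^{-1})$.*

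*(a) The integral $\int_{[M_\sigma]^{\rm vir}}\kappa^a\gamma$ is the same for all generic $\sigma\in U$. In particular, it equals the stable pair invariant.*

*(b) If $z>\delta^{3/2}$, this integral is zero and $v$ is $a$-null.*

*Proof.* Fix $\sigma_0\in U$ and a framing, and let $\sigma$ be generic and near $\sigma_0$. Take $\theta$ close to $\theta_\sigma$ with $\theta(v)=0$, and take the $\mu_i$ very small. By Lemma 7, $M^\omega$ is then the flag bundle of $V$ over $M_\sigma$. So
$$\langle\kappa^a\gamma\rangle_\omega=N!\int_{[M_\sigma]^{\rm vir}}\kappa^a\gamma .$$
By Proposition 10, the integral is constant on the generic points near $\sigma_0$. Since $U$ is connected, (a) follows.

If $z>\delta^{3/2}$, then (4) shows that $3z/(2\delta)\in C$. For slightly smaller $c$ we have $h_c(v)<0$, so $M_\sigma$ is empty for $\sigma\in U_c$. Hence all the integrals in (a) vanish.

Tautological classes on a flag bundle over $M_\sigma$ push forward to classes $\gamma$ of the stated form. So the integrals defining nullity vanish on these flag bundles. By Proposition 10, they vanish for all regular weights. ∎

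## 5 Computations

Let $b=\iota d-2a\geq0$. For a splitting, put $b'=\iota d'-2a'$. By (5) and (6),
$$b'\le b+2-\iota u. \tag{9}$$
Recall that $v'$ is $a'$-null whenever $b'<0$.

### 5.1 Proof of Proposition 4

In case (ii), suppose that there is a splitting at $c$. Then $h_c(v)\ge0$, so
$$c\ge \frac{3e}{2d}>\frac32\sqrt\delta+\frac2{\iota D}.$$
Since $1\le s<\sqrt\delta$, equation (5) gives $\iota u>2$. Thus $b'<0$ by (9). Every $c$ is harmless, and Corollary 11 applies.

In case (i) we have $D=1$ and $\iota=4$. Put $f(b)=b(b+6)/32$. We prove by induction on $d\ge0$ that $v$ is $a$-null whenever $b\ge0$ and $e>d^{3/2}+f(b)$. If $d=0$, then $h_c(v)=-e<0$ and all the moduli spaces are empty. For $d>0$ we show that every $c\in C$ is harmless. Corollary 11 then gives both the induction step and the proposition.

Consider a splitting. We have $e=e'+sd'-s^3/6+z_2$ and $c=\frac32s+u/s$. Inequality (2) applies to $w_2$, because the term $Q[-1]$ in (3) only lowers $z$. It gives
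$$e\le e'+sd'+s^3+\tfrac32su+\frac{u^2}{2s}. \tag{10}$$

Put $t=\sqrt d$ and $t'=\sqrt{d'}$. From $c>\frac32t$ we get
$$t'^2=d-cs+\tfrac12s^2<(t-s)\left(t-\tfrac12s\right).$$
In particular $t'-\frac12s<t-s$. Therefore
$$t'^2\left(t'-\tfrac12s\right)\le(t-s)^2\left(t+\tfrac12s\right)=t^3-\tfrac32st^2+\tfrac12s^3 .$$
Since $u=t^2-t'^2-s^2$, this says that $d'^{3/2}+sd'+s^3+\frac32su\le d^{3/2}$. Combining it with (10), we obtain
$$e'-d'^{3/2}\ \ge\ e-d^{3/2}-\tfrac12u^2\ >\ f(b)-\tfrac12u^2 .$$

We may assume $b'\ge0$. By (9), $b\ge b'+(4u-2)$. The function $f$ is increasing and superadditive on $[0,\infty)$, and
$$f(4u-2)=\tfrac12u^2+\tfrac14(u-1)\ge\tfrac12u^2.$$
So $e'>d'^{3/2}+f(b')$. As $d'<d$, the class $v'$ is $a'$-null by induction. ∎

### 5.2 Proof of Proposition 5

Now $\delta=m^2$ and $b=0$. In any splitting we have $1\le s\le m-1$, so
$$u>\tfrac32Ds(m-s)\ge\tfrac32D .$$
Since $\iota D\ge2$, we get $\iota u>2$. Thus every $c\in C$ is harmless, and Corollary 11(b) gives the vanishing for $z>m^3$.

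It remains to compute the invariant for $z=m^3$. Put $c_0=\frac32m$. Then $\rho=m/2$, $h_{c_0}(v)=0$, and $C=(c_0,\infty)$. The objects
$$A=\mathcal O(-mH),\qquad B=\mathcal O(-2mH)[1]$$
lie in $\mathcal P_{c_0}$ and have $h_{c_0}=0$.

**Lemma 12.** *The simple objects of $\mathcal P_{c_0}$ with $h_{c_0}=0$ are $A$ and $B$.*

*Proof.* Let $S$ be such an object. Then $Q=0$ in (3). Moreover $S$ is tilt stable, since a destabilizing subobject of slope zero would have a proper nonzero image in $\mathcal P_{c_0}$. By Fact 3, the function $\alpha^2x^\beta/6-z^\beta$ on the curve $\nu_{\alpha,\beta}(S)=0$ has a local minimum at $(\rho,-c_0)$.

If $r=0$, this curve is vertical and the function is strictly increasing in $\alpha$, which is impossible. So $r\ne0$, and the derivative with respect to $\beta$ is $-\Delta/(3r)$. Hence $\Delta=0$. Together with $\nu=h_{c_0}=0$, this shows that $\mathrm{ch}(S)=r\,\mathrm{ch}(A)$ if $r>0$, and $\mathrm{ch}(S)=|r|\,\mathrm{ch}(B)$ if $r<0$.

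Let $r>0$. At $\beta=-m-\iota/2$ and small $\alpha$, both $S$ and $A\otimes K_X[1]$ are semistable, of positive and negative slope respectively. By Serre duality, $\operatorname{Ext}^{\ge2}(A,S)=0$. Since $\chi(A,S)=r>0$, there is a nonzero map $A\to S$. It is surjective in $\mathcal P_{c_0}$, and comparing central charges shows that it is an isomorphism.

Let $r<0$. At $\beta=-2m+\iota/2$ and small $\alpha$, the objects $\mathcal O((\iota-2m)H)$ and $S$ are semistable, of positive and negative slope respectively. So $\operatorname{Ext}^{\ge2}(S,B)=0$, and we obtain an isomorphism $S\to B$ in the same way.

Finally, the simple factors of $A$ and $B$ have $h_{c_0}=0$. Since the classes of $A$ and $B$ are independent, both objects are simple. ∎

By Lemma 12, an object $E\in\mathcal P_{c_0}$ of class $v$ has factors $A,A,B$. We have $\operatorname{Ext}^1(A,A)=\operatorname{Ext}^1(A,B)=0$. So $E$ is the cone of a map
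$$(f_1,f_2)\colon\ \mathcal O(-2mH)\to\mathcal O(-mH)^2,\qquad f_1,f_2\in W:=H^0(\mathcal O(mH)).$$

Take $c$ slightly larger than $c_0$, and a generic $\sigma\in U_c$ close to $\sigma_c$. Since $\ell_c(A)=m(c_0-c)<0$, we have $\theta_\sigma(A)<0$. We apply Lemma 7 at $\sigma_{c_0}$.

If $f_1,f_2$ are dependent, then $A$ is a summand of $E$, and $E$ is unstable. If they are independent, then $\operatorname{Hom}(E,A)=0$. The proper nonzero subobjects of $E$ are then isomorphic to $A$ or $A^2$, and $E$ is stable. So the points of $M_\sigma$ are those of $\mathrm{Gr}(2,W)$.

Let $\mathcal U$ be the tautological subbundle. The corresponding family is
$$\mathbb E=\bigl[\Lambda^2\mathcal U\boxtimes\mathcal O(-2mH)\to\mathcal U\boxtimes\mathcal O(-mH)\bigr].$$
This resolution and Kodaira vanishing give
$$\operatorname{Ext}^1(\mathbb E,\mathbb E)=\operatorname{Hom}(\mathcal U,W/\mathcal U),\qquad \operatorname{Ext}^2(\mathbb E,\mathbb E)=\mathcal U\otimes H^3(\mathcal O(-mH)).$$
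Therefore $M_\sigma\cong \mathrm{Gr}(2,W)$, with virtual class $c_2(\mathcal U)^k$, where $k=h^3(\mathcal O(-mH))$.

The resolution also gives $\kappa=c_2(\mathcal U)$. By Riemann–Roch, $k+a=\dim W-2$. So by Corollary 11(a), the stable pair invariant is
$$\int_{\mathrm{Gr}(2,W)}c_2(\mathcal U)^{\dim W-2}=1 .$$
This completes the proof of Proposition 5. ∎
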